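\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{qn}[thm]{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\car}{\curvearrowright}
\newcommand{\cv}{\overline{cv}_n}
\newcommand{\CV}{\overline{CV}_n}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}

\title{Hyperfiniteness for boundary actions of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the orbit equivalence relation of $\Out(F_n)$ on compactified Outer space is Borel hyperfinite. We deduce the same for its actions on the Gromov boundaries of the free factor graph, the cyclic splitting graph and the co-surface graph. The proof reduces the problem to tail equivalence by magnifying an $\R$-tree along finitely many canonical orbits of directions.
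\end{abstract}

\maketitle

\section{Introduction}

Many boundary actions in geometric group theory are amenable, and are therefore hyperfinite off a null set for every measure \cite{CFW81}. It is a well-known open problem whether the null set can always be dispensed with (see \cite{JKL02}). So far, Borel hyperfiniteness has needed a separate geometric argument for each family of actions.

The first such result, for free groups, follows from the work of Dougherty, Jackson and Kechris on tail equivalence \cite{DJK94}. It was extended to cubulated hyperbolic groups in \cite{HSS20} and to all hyperbolic groups in \cite{MS20} (see also \cite{NV23}). Przytycki and Sabok \cite{PS21} then treated mapping class groups acting on the boundaries of the arc graph and the curve graph. Kunnawalkam Elayavalli, Oyakawa, Shinko and Spaas \cite{KOSS24} gave a criterion for actions on countable trees, and Oyakawa \cite{Oya24} showed that every countable acylindrically hyperbolic group acts acylindrically on some hyperbolic Cayley graph with hyperfinite boundary action. Later work covers virtually special actions \cite{Oya25}, tree decompositions \cite{KM26} and products of trees \cite{Oya26}.

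The natural case to consider after mapping class groups is $\Out(F_n)$, and to our knowledge it has remained open. Oyakawa's theorem applies to this group, but it concerns an auxiliary graph. For the standard boundaries, the closest result is due to Bestvina, Guirardel and Horbez \cite{BGH22}. They proved amenability of the action on arational trees, which are the trees describing the boundary of the free factor graph. Our main theorem gives Borel hyperfiniteness, and does so on the whole compactification of Outer space.

\begin{mthm}\label{A}
For every $n\ge2$, the action of $\Out(F_n)$ on compactified Outer space $\CV$ is Borel hyperfinite.
\end{mthm}

The trees in $\CV$ need not be arational, geometric or uniquely ergodic. For $n\ge3$ some of them have non-amenable stabilizers in $\Out(F_n)$, so the action itself is not amenable. From Theorem~\ref{A} we obtain the analogue of the theorem of Przytycki and Sabok.

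\begin{mthm}\label{B}
Let $n\ge3$, and let $\mathcal G$ be the free factor graph, the cyclic splitting graph or the co-surface graph of $F_n$. Then the action of $\Out(F_n)$ on the Gromov boundary $\partial\mathcal G$ is Borel hyperfinite.
\end{mthm}

This determines these equivalence relations completely.

\begin{cor}\label{iso}
For $\mathcal G$ as above, there is a Borel isomorphism $\partial\mathcal G\to\partial F_2$ which takes the $\Out(F_n)$-orbits onto the $F_2$-orbits.
\end{cor}

Our strategy comes from \cite{KOSS24}. The boundary of a tree is the space of geodesic rays modulo the shift, and the idea of that paper is to divide by the group first and by the shift afterwards. A chain condition on stabilizers makes the first quotient standard Borel, and the second is then a tail equivalence relation. In our setting a boundary point is itself an $\R$-tree. The role of a ray is played by that tree together with finitely many arcs in it, and the shift becomes magnification of the tree at the initial points of these arcs. The main geometric step, Proposition~\ref{special}, finds finitely many canonical orbits of directions such that arbitrarily short arcs in these directions, together with the simplicial edges, still generate the tree. The overlaps between translates of the arcs give a sequence of elements of $F_n$, to which the argument of \cite{KOSS24} applies.

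Shortening the arcs is in the spirit of Rauzy induction, which was adapted to $\R$-trees in \cite{CHR15}. Finite collections of germs at branch points are also central in \cite{BGH22}, and \cite{PS21} likewise reaches tail equivalence up to finite index. In Section~\ref{beyond} we note that Theorem~\ref{A} fails for the space of all actions on $\R$-trees.

\section{Preliminaries}

\subsection{Equivalence relations}
A \textbf{CBER} is a Borel equivalence relation with countable classes on a standard Borel space. We write $E_G^X$ for the orbit equivalence relation of an action $G\car X$. A \textbf{Borel reduction} of $E$ to $E'$ is a Borel map $f$ such that $x\mathrel Ey\iff f(x)\mathrel{E'}f(y)$. A CBER is \textbf{smooth} if it Borel reduces to equality on $[0,1]$. It is \textbf{Borel hyperfinite} if it is the union of an increasing sequence of CBERs with finite classes. Two sequences are \textbf{tail equivalent} if they become equal after deleting a finite initial segment from each. We use the following standard facts.
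\begin{itemize}
\item[(E1)] A CBER is smooth if and only if its domain is covered by countably many Borel sets, each meeting every class at most once. In particular, Borel subequivalence relations of smooth CBERs are smooth.
\item[(E2)] An equivalence relation with countable classes which Borel reduces to tail equivalence on $Q^\N$, with $Q$ standard Borel, is Borel hyperfinite \cite[Theorems 5.1 and 8.1]{DJK94}.
\item[(E3)] Among CBERs, Borel hyperfiniteness passes to subrelations and pulls back under Borel reductions. It also passes from $E'$ to $E\supseteq E'$ when every $E$-class contains finitely many $E'$-classes \cite[Proposition 1.3]{JKL02}.
\end{itemize}

The first lemma is the main step in the proof of \cite[Theorem A]{KOSS24}.

\begin{lem}\label{chain}
Let a countable group $G$ act on a countable set $V$. If every sequence in $V^\N$ has the same stabilizer as one of its finite initial segments, then $E_G^{V^\N}$ is smooth.
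\end{lem}
\begin{proof}
For a finite sequence $\sigma$, the set of extensions of $\sigma$ fixed by $\Stab(\sigma)$ is closed and meets each orbit at most once. These sets cover $V^\N$, so (E1) applies.
\end{proof}

Our shift will have continuous time. The next lemma discretizes it, much as one constructs a cross section for a flow.

\begin{lem}\label{flow}
Let $X$ be a standard Borel space, and let $R$ be a smooth CBER on $X\times[0,\infty)$ such that
\[
(x,s)\mathrel R(y,t)\implies(x,s+u)\mathrel R(y,t+u)\quad\text{for all }u\ge0.
\]
Write $x\mathrel Ey$ if $(x,s)\mathrel R(y,t)$ for some $s,t$. If the equivalence relation $E$ has countable classes, then it is Borel hyperfinite.
\end{lem}
\begin{proof}
Let $\varphi$ be a Borel reduction of $R$ to equality on $[0,1]$. Let $Q=\prod_{q\in\Q_{>0}}[0,q]$, with a compatible metric, and put
\[
\psi_x(t)=\Big(\int_t^{t+q}\varphi(x,u)\,du\Big)_{q}\in Q.
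\]
This is Borel in $(x,t)$ and continuous in $t$. If $x\mathrel Ey$, then the paths $\psi_x$ and $\psi_y$ eventually agree after a translation of time. Conversely, if $\psi_x(s)=\psi_y(t)$, then $\varphi(x,s+u)=\varphi(y,t+u)$ for almost every $u\ge0$, so $x\mathrel Ey$. By (E2), it suffices to assign to $x$, in a Borel way, a sequence of values of $\psi_x$ whose tail class is $E$-invariant. There are three cases, each of them $E$-invariant.

If $\psi_x$ is eventually constant, take the constant sequence with that value.

If $\psi_x$ converges to $z$ but is not eventually constant, let $t_k$ be the last time at which its distance to $z$ is at least $2^{-k}$, or $0$ if there is none. Then $t_k\to\infty$, and we take $(\psi_x(t_k))_k$.

Otherwise $\psi_x$ has at least two cluster points. Enumerate the pairs of disjoint closed balls with rational radii and centers in a fixed countable dense set. Let $(A,B)$ be the first pair such that both balls are visited at arbitrarily late times. Let $t_0$ be the first visit to $A$, let $t_1$ be the first later visit to $B$, let $t_2$ be the first visit to $A$ after that, and so on. By continuity $t_k\to\infty$. If $\psi_x(\tau)\in A$, then the first $t_k$ exceeding $\tau$ is the first visit to $B$ after $\tau$. Hence the tail class of $(\psi_x(t_k))_k$ is $E$-invariant.

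Since the paths are continuous, all of these choices are Borel.
\end{proof}

\subsection{Trees}
Fix $n\ge2$ and a basis $a_1,\dots,a_n$ of $F=F_n$. An \textbf{$F$-tree} is an $\R$-tree with a minimal isometric action of $F$ without a global fixed point. An \textbf{arc} is a segment $[x,y]$ with $x\ne y$. An $F$-tree is \textbf{very small} if the pointwise stabilizer of every arc is trivial or maximal cyclic, and that of every tripod is trivial. Such a tree $T$ is determined up to equivariant isometry by its translation length function $\ell_T\in\R^F$ \cite{CM87}. We write $\cv\subseteq\R^F$ for the space of very small $F$-trees. Its quotient by scaling is the \textbf{compactified Outer space} $\CV$ \cite{CL95,BF94,Hor17}. We identify $\CV$ with the subset of $\cv$ on which the translation lengths of the words of length at most $2$ add up to $1$.

A \textbf{direction} based at $x\in T$ is a germ at $x$ of arcs $[x,y]$. A \textbf{branch point} is a point with at least three directions. An \textbf{edge} is a maximal arc with no branch point in its interior. A direction \textbf{lies in} an arc $J$ if it is represented by a subarc of $J$, with either orientation. We call a direction \textbf{diffuse} if it lies in no edge, and an arc \textbf{diffuse} if every direction lying in it is diffuse.

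We need the following facts about $\cv$ and about a tree $T\in\cv$.
\begin{itemize}
\item[(T1)] The tree $T$ is not a line, and every arc is contained in the axis of a hyperbolic element \cite{Pau89}. Consequently, each component of the complement of a point contains a translate of any given arc, and any arc joining two branch points is the bridge between two disjoint axes.
\item[(T2)] Point stabilizers are finitely generated, and there are finitely many orbits of directions based at branch points \cite{GL95} (see also \cite{Hor17}).
\item[(T3)] There are finitely many orbits of edges, and every arc is a finite concatenation of diffuse arcs and subarcs of edges. A diffuse arc has trivial pointwise stabilizer, and branch points are dense in it. If $T$ has a diffuse arc, then collapsing all edges gives a very small tree with dense orbits, in which every diffuse arc embeds isometrically. This is Levitt's decomposition \cite{Lev94}, combined with the triviality of arc stabilizers in very small trees with dense orbits \cite{LL03}.
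\item[(T4)] If $T$ has dense orbits and $\delta>0$, then there are a simplicial $F$-tree $S$ with free action and a continuous equivariant surjection $f:S\to T$ such that $f([u,v])$ lies in the $\delta$-neighborhood of $[f(u),f(v)]$ for all $u,v\in S$ \cite[Section 2]{LL03}.
\item[(T5)] The space $\cv$ has finite topological dimension \cite{BF94,GL95}.
\end{itemize}

The next lemma is a standard kind of consequence of (T4).

\begin{lem}\label{overlap}
Let $I,J$ be diffuse arcs in $T\in\cv$, and let $\eta>0$. Then $I\cap gJ$ has length at least $\eta$ for only finitely many $g\in F$.
\end{lem}
\begin{proof}
After collapsing the edges, we may assume that $T$ has dense orbits. Take $f:S\to T$ as in (T4) with $2\delta<\eta$, and arcs $\tilde I,\tilde J\subseteq S$ whose images contain $I,J$. For all but finitely many $g$, the arcs $\tilde I$ and $g\tilde J$ are disjoint. For such $g$, pick a point $w$ on the bridge between them. Every $y\in I\cap gJ$ can be written as $f(u)=f(v)$ with $u\in\tilde I$ and $v\in g\tilde J$. Since $w\in[u,v]$, the point $y$ is within $\delta$ of $f(w)$. So $I\cap gJ$ has length at most $2\delta$.
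\end{proof}

\section{Special directions}

Throughout this section, fix $T\in\cv$. Let $D(T)$ be the set of its directions, and let $D(J)$ be the set of those lying in an arc $J$. The sets $D(J)$ form a basis for a Hausdorff topology on $D(T)$. We order $D([x,y])$ by the distance from $x$ to the base point, and at a common base point we put the direction towards $x$ first. This is a complete linear order with endpoints (a split interval), and it induces the topology of $D([x,y])$. So $D([x,y])$ is compact and open, and each of its non-empty closed subsets has a first element.

Fix $o\in T$, and cut the convex hull of $o,a_1o,\dots,a_no$ into arcs $K_1,\dots,K_r$ which meet only at endpoints. By minimality, every arc of $T$ can be subdivided into finitely many subarcs, each contained in a translate of some $K_i$. Hence the compact open set $\Omega=\bigsqcup_iD(K_i)$ meets every orbit in $D(T)$.

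A \textbf{minimal set} is a minimal non-empty closed $F$-invariant subset of $D(T)$. By compactness of $\Omega$, every non-empty closed invariant set contains a minimal set. Distinct minimal sets are disjoint, and a minimal set with an isolated point is a single orbit. We call a minimal set \textbf{diffuse} if it consists of diffuse directions.

A \textbf{weight} is an $F$-invariant function $\rho$ from unoriented arcs to $[0,\infty)$ which is additive under subdivision. We write $\rho(x,y)=\rho([x,y])$ and $\rho(x,x)=0$. The following is a version of Plante's construction of transverse measures \cite{Pla75}.

\begin{lem}\label{weight}
For every minimal set $M$, there is a weight $\rho_M$ such that $\rho_M(J)>0$ if and only if $D(J)\cap M\neq\emptyset$.
\end{lem}
\begin{proof}
Fix $d\in M\cap\Omega$. Given a finite symmetric set $S\subseteq F$, let $B_k$ be the set of directions reached from $d$ by at most $k$ steps $e\mapsto se$, with $s\in S$, without leaving $\Omega$. Identify the $K_i$ isometrically with disjoint intervals of $\R$. Each step is then given by one of finitely many isometries of $\R$. These generate a virtually abelian group, so $|B_k|$ grows at most polynomially. Given $\varepsilon>0$, choose $k$ with $|B_{k+1}|\le(1+\varepsilon)|B_k|$, and let $\mu_{S,\varepsilon}$ be the uniform probability measure on $B_k$. If $s\in S$ and $A,sA\subseteq\Omega$, then $s(A\cap B_k)\subseteq sA\cap B_{k+1}$, and so
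\[
\mu_{S,\varepsilon}(A)\le\mu_{S,\varepsilon}(sA)+\varepsilon.
\]
Take a pointwise cluster point $\mu$ as $S$ exhausts $F$ and $\varepsilon\to0$. It is a finitely additive probability measure on the subsets of $\Omega$, concentrated on $M$, and $\mu(gA)=\mu(A)$ whenever $A,gA\subseteq\Omega$.

Given an arc $J$, subdivide it into arcs $J_k$ and choose $g_k\in F$ with $D(g_kJ_k)\subseteq\Omega$. Put $\rho_M(J)=\sum_k\mu(D(g_kJ_k))$. Passing to common refinements shows that this is independent of the choices and defines a weight. It vanishes on $J$ if $D(J)$ misses $M$. If $D(J)$ meets $M$, then by minimality and compactness finitely many translates of $D(J)$ cover $M\cap\Omega$. Some $D(gJ)\cap D(K_i)$ then has positive measure, so $\rho_M(J)>0$.
\end{proof}

A weight $\rho$ is a pseudometric on $T$ satisfying the four-point condition. So there are an $\R$-tree $T_\rho$ with an isometric $F$-action and an equivariant map $\pi:T\to T_\rho$ such that $\pi x$ and $\pi y$ are at distance $\rho(x,y)$, and $T_\rho$ is the convex hull of $\pi(T)$ (see \cite[Chapter 2]{Chi01}). By additivity, $y\in[x,z]$ implies $\pi y\in[\pi x,\pi z]$.

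Let $C_g\subseteq T$ be the axis or the fixed set of $g\in F$. For $z\in C_g$ and $k\ge0$ we have $\rho(z,g^kz)=k\rho(z,gz)$. So the translation length of $g$ in $T_\rho$ is $\ell_\rho(g)=\rho(z,gz)$, which is linear in $\rho$.

\begin{lem}\label{verysmall}
If a non-zero weight $\rho$ vanishes on all edges, then $T_\rho\in\cv$.
\end{lem}
\begin{proof}
Every point of $T_\rho$ lies in some $[\pi x,\pi y]$ with $\rho(x,y)>0$. By (T1), $[x,y]\subseteq C_g$ for some hyperbolic $g$. Then $\ell_\rho(g)>0$, and the axis of $g$ in $T_\rho$ contains $[\pi x,\pi y]$. So $T_\rho$ is a union of axes, and hence is an $F$-tree.

We show that its arc stabilizers are trivial. Let $g\ne1$ satisfy $\ell_\rho(g)=0$. Then $\rho$ vanishes on all arcs in $C_g$. This follows from periodicity if $g$ is hyperbolic in $T$, and from (T3) if $g$ is elliptic in $T$. So $\pi(C_g)$ is a single point $c$. For every $z\in T$, the segment $[z,gz]$ meets $C_g$, so $c\in[\pi z,g\pi z]$. Every $w\in T_\rho$ lies in some $[c,\pi z]$, and therefore $c\in[w,gw]$. Thus $g$ fixes only $c$.
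\end{proof}

The next proof adapts the dimension argument which Guirardel \cite{Gui00} used to bound the number of ergodic length measures.

\begin{lem}\label{finmin}
There are only finitely many diffuse minimal sets.
\end{lem}
\begin{proof}
Suppose that $M_1,M_2,\dots$ are distinct diffuse minimal sets. By (T2), each orbit of points carries finitely many orbits of directions. So after passing to a subsequence, we may assume that
\begin{enumerate}
\item no $M_j$ contains a direction based at an endpoint of an edge;
\item if $i\neq j$ and both $M_i$ and $M_j$ are single orbits, then no direction in $M_i$ has the same base point as a direction in $M_j$.
\end{enumerate}
By Lemma~\ref{verysmall}, every non-zero finite combination of the length functions of the weights $\rho_{M_j}$ with non-negative coefficients lies in $\cv$. By (T5), these functions are linearly dependent. Hence there are disjoint non-empty finite sets $A,A'$ and coefficients $c_j>0$ such that
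\[
\rho=\sum_{j\in A}c_j\rho_{M_j}\qquad\text{and}\qquad\rho'=\sum_{j\in A'}c_j\rho_{M_j}
\]
satisfy $\ell_\rho=\ell_{\rho'}$. Put $M=\bigcup_{j\in A}M_j$ and $M'=\bigcup_{j\in A'}M_j$.

If $[u,v]$ is the bridge between disjoint axes $C_g$ and $C_h$, then a fundamental domain in $C_{gh}$ is made of translates of fundamental domains in $C_g$ and $C_h$ and two translates of $[u,v]$. So
\[
2\rho(u,v)=\ell_\rho(gh)-\ell_\rho(g)-\ell_\rho(h),
\]
and similarly for $\rho'$. By (T1), we get $\rho(u,v)=\rho'(u,v)$ for all branch points $u,v$.

Let $d\in M$. Since $M'$ is closed, $d$ is represented by a diffuse arc $J$ such that $D(J)$ misses $M'$. Then $\rho(u,v)=\rho'(u,v)=0$ for all branch points $u,v\in J$. These are dense in $J$, so no direction in $M\cap D(J)$ is based in the interior of $J$. Thus $d$ is isolated in $M$. The same holds for $M'$. It follows that $M_j$ is a single orbit for each $j\in A\cup A'$, and that only finitely many directions of $M\cup M'$ lie in any arc.

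Finally, let $d\in M$ be based at $x$. By (1), all directions at $x$ are diffuse. So $d$ lies in an arc $[u,v]$ between branch points which is so short that all directions of $M\cup M'$ lying in it are based at $x$. Since $\rho'(u,v)=\rho(u,v)>0$, one of them belongs to $M'$. This contradicts (2).
\end{proof}

\begin{defn}
A direction $d$ is \textbf{exposed} if there is an arc $[p,y]$, with $p$ a branch point, such that $d$ is the first element of $Fd\cap D([p,y])$. A diffuse direction is \textbf{special} if it is based at a branch point, or if it is exposed and belongs to a minimal set.
\end{defn}

Directions at branch points alone would not be enough for what follows. For example, two trees with dense orbits can be glued at endpoints of their metric completions, and the gluing point then has only two directions.

\begin{prop}\label{special}
\leavevmode
\begin{enumerate}
\item There are finitely many orbits of special directions.
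\item Let $\mathcal J$ be an $F$-invariant family of arcs which contains every edge and a representative of every special direction. Then every arc of $T$ is covered by finitely many members of $\mathcal J$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By (T2) and Lemma~\ref{finmin}, it suffices to show that a diffuse minimal set $M$ contains finitely many orbits of exposed directions. Let $\rho=\rho_M$, and consider $\pi:T\to T_\rho$.

Let $d\in M$ be exposed, as witnessed by $[p,y]$. The directions preceding $d$ in $D([p,y])$ form an open set which misses $Fd$, and hence misses $M$. So $d$ is the first element of $M$ in $[p,y]$. By (T1), each component of $T\setminus\{p\}$ contains a point at positive $\rho$-distance from $p$, so $\pi p$ is a branch point of $T_\rho$. Since $\rho(p,y)>0$, the arc $[\pi p,\pi y]$ defines a direction at $\pi p$.

We claim that this direction determines $d$. Suppose that another exposed direction $d'\in M$, with witness $[p',y']$, gives the same direction of $T_\rho$. Then $\rho(p,p')=0$, and
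\[
2\rho([p,y]\cap[p,y'])=\rho(p,y)+\rho(p,y')-\rho(y,y')>0.
\]
By the inequality, $[p,y]$ and $[p,y']$ have the same first element of $M$. The arcs $[p,y']$ and $[p',y']$ differ only by initial segments contained in $[p,p']$, in which no element of $M$ lies. So they too have the same first element of $M$, and $d=d'$.

This construction is equivariant. By Lemma~\ref{verysmall} we may apply (T2) to $T_\rho$, and (1) follows.

(2) The directions lying in no member of $\mathcal J$ form a closed invariant set of diffuse directions. Suppose that it is non-empty, and let $M$ be a minimal set inside it. Choose an arc which starts at a branch point and in which some element of $M$ lies. The first such element is exposed, hence special, and so it lies in a member of $\mathcal J$. This is a contradiction. Therefore the open sets $D(J)$, for $J\in\mathcal J$, cover $D(T)$. For any arc $I$, finitely many of them cover the compact set $D(I)$, and the corresponding arcs cover $I$.
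\end{proof}

\section{The action on compactified Outer space}

A \textbf{framed tree} is a tuple $\mathbf T=(T;I_1,\dots,I_m)$, where $T\in\cv$ and the $I_i$ are oriented diffuse arcs of length $1$ whose initial directions represent the orbits of special directions, each exactly once. We allow $m=0$. Two framed trees with the same $m$ are \textbf{isomorphic} if there are $\alpha\in\Aut(F)$ and an isometry $f:T\to T'$ such that $f(gx)=\alpha(g)f(x)$ and $f$ takes each oriented arc $I_i$ to a translate of $I'_i$.

For $t\ge0$, let $\sigma_t\mathbf T$ be the framed tree obtained by multiplying the metric by $e^t$ and replacing each $I_i$ by its initial segment of length $1$ in the new metric. The operations $\sigma_t$ preserve isomorphism, and $\sigma_s\sigma_t=\sigma_{s+t}$.

To speak of Borel families of framed trees, we code their points. Given $T\in\cv$, let $(a,b)$ be the first pair, in a fixed enumeration of $F^2$, of hyperbolic elements with disjoint axes. Let $o_T$ be the point of $C_a$ nearest to $C_b$. The distance from $o_T$ to $go_T$ is a Borel function of $T$, because the topology of $\cv$ is the equivariant Gromov topology \cite{Pau89}. Let $(g,t)$ code the point of $[o_T,go_T]$ at distance $t$ from $o_T$, and let $(g,t,h)$ code the direction from this point towards $ho_T$, whenever these exist. By (T1), every point and every direction has a code, and it has only countably many. Distances between translates of coded points are Borel functions of $T$ and the codes. So a condition is Borel if it can be expressed using these distances and quantifiers over countable sets.

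\begin{lem}\label{borel}
One can assign to each $x\in\CV$, in a Borel way, a framed tree $\mathbf T(x)$ whose underlying tree represents $x$, together with representatives for its orbits of edges.
\end{lem}
\begin{proof}
The branch points of $T$ are the centers of the tripods spanned by three points of $Fo_T$, so we may quantify over them. An arc is diffuse if and only if branch points are dense in it, and a direction is diffuse if and only if its short representatives are. An arc is an edge if and only if it has no branch point in its interior and each endpoint is a branch point or carries a diffuse direction. In the definition of an exposed direction we may take $y\in Fo_T$. Hence all these conditions are Borel.

Let $d$ be a direction, let $J$ be the arc given by a code for $d$, and let $J_k$ be the initial segment of $J$ of relative length $1/k$. Define $\Omega$ using $o=o_T$. We claim that $\overline{Fd}$ is minimal if and only if
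\[
\text{for every $k\ge1$ there is a finite $A\subseteq F$ with }Fd\cap\Omega\subseteq A\cdot D(J_k).
\]
Necessity follows from compactness. Conversely, since $\Omega$ is open and $A\cdot D(J_k)$ is closed, the condition gives $\overline{Fd}\cap\Omega\subseteq A\cdot D(J_k)$. So every orbit in $\overline{Fd}$ meets every $D(J_k)$, and hence has $d$ in its closure. This proves the claim.

Thus the codes of special directions, and those of edges, form Borel sets with countable sections over $\CV$. By the Lusin--Novikov theorem \cite[18.10]{Kec95}, they can be enumerated by Borel functions. Keep the first code from each of the finitely many orbits. Represent the chosen special directions by diffuse arcs of a common length $1/k$ along their codes, with $k$ least possible, and multiply the metric by $k$.
\end{proof}

On $Y=\CV\times[0,\infty)$, define
\[
(x,s)\mathrel R(y,t)\iff\sigma_s\mathbf T(x)\text{ is isomorphic to }\sigma_t\mathbf T(y).
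\]
The underlying tree of $\sigma_t\mathbf T(y)$, as an element of $\cv$, determines $(y,t)$. Since $\Aut(F)$ is countable, $R$ has countable classes. It is also Borel. Indeed, once we fix $\alpha$ and the translates of the $I_i'$, an isomorphism exists if and only if the length functions match and the distances between all translates of the endpoints of the arcs match. The relation $R$ is our counterpart of the orbit equivalence relation on geodesic rays in \cite{KOSS24}.

We now attach a sequence of group elements to a framed tree. Let $\gamma_i:[0,1]\to T$ parametrize $I_i$. An \textbf{overlap} is a triple $(i,j,g)$ such that $I_i\cap gI_j$ is an arc. Its \textbf{shape} is the tuple $(i,j,s,s',t,t')$ with $s<s'$ given by
\[
I_i\cap gI_j=\gamma_i([s,s']),\qquad\gamma_i(s)=g\gamma_j(t),\qquad\gamma_i(s')=g\gamma_j(t').
\]
Distinct overlaps have distinct shapes, since diffuse arcs have trivial stabilizers. List the overlaps by decreasing length, breaking ties by the lexicographic order on shapes. By Lemma~\ref{overlap}, this list is finite or of order type $\omega$. If it is finite, pad it with a symbol $*$. It is then an element of $V_m^\N$, where
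\[
V_m=\{*\}\cup(\{1,\dots,m\}^2\times F).
\]
The \textbf{record} of the framed tree consists of $m$, this sequence of overlaps, the corresponding sequence of shapes, and the non-decreasing list of edge lengths, with one entry for each orbit of edges.

\begin{lem}\label{record}
Only countably many $T\in\cv$ underlie a framed tree with a given record.
\end{lem}
\begin{proof}
Given a framed tree, choose representatives $I_{m+1},\dots,I_{m+l}$ for the orbits of edges, in order of length, with isometric parametrizations $\gamma_{m+1},\dots,\gamma_{m+l}$. For any two endpoints $e,e'$ of the arcs $I_1,\dots,I_{m+l}$, the set $\{g\in F:e=ge'\}$ is empty or a coset of a finitely generated subgroup, by (T2). These sets form a finite table, for which there are countably many possibilities. It therefore suffices to show that two framed trees $\mathbf T,\mathbf T'$ with the same record and the same table have equivariantly isometric underlying trees.

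We claim that for all $i,j\le m+l$,
\[
g\gamma_i(s)=h\gamma_j(t)\implies g\gamma'_i(s)=h\gamma'_j(t).
\]
Let $x\in T$ be the point on the left. There are three cases.
\begin{enumerate}
\item The point $x$ is an endpoint of both $gI_i$ and $hI_j$. Then the claim follows from the table.
\item The intersection $gI_i\cap hI_j$ is an arc. Then the two arcs are both diffuse or both edges. If they are diffuse, the claim follows from the record. If they are edges, then they coincide, so $i=j$ and $g^{-1}h$ permutes the endpoints of $I_i$. By the table, it permutes the endpoints of $I_i'$ in the same way, and the claim follows.
\item The arcs meet only at $x$, which is interior to one of them. Then $x$ is a branch point. Every direction at $x$ is special or lies in an edge ending at $x$, so it lies in a translate of some $I_k$ having $x$ as an endpoint. Choose one such translate sharing a direction at $x$ with $gI_i$, and another sharing a direction at $x$ with $hI_j$. Applying cases (2), (1) and (2) in turn gives the claim.
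\end{enumerate}
By the claim and Proposition~\ref{special}(2), the formula $g\gamma_i(s)\mapsto g\gamma'_i(s)$ defines an equivariant map $T\to T'$. Every arc is covered by finitely many arcs on which this map is isometric, so it is $1$-Lipschitz. By symmetry it has a $1$-Lipschitz inverse, so it is an isometry.
\end{proof}

\begin{prop}\label{smooth}
The CBER $R$ is smooth.
\end{prop}
\begin{proof}
Let $G_m=F^m\rtimes\Aut(F)$ act on $V_m$ by fixing $*$ and by
\[
(u_1,\dots,u_m;\alpha)\cdot(i,j,g)=(i,j,u_i\alpha(g)u_j^{-1}).
\]
We check the hypothesis of Lemma~\ref{chain} by the usual proof that free groups are equationally Noetherian \cite{Gub86}. (Stronger, uniform chain conditions are proved in \cite{GL15}.) Embed $F$ in $\mathrm{SL}_2(\Z)$. An element of $G_m$ is determined by the matrices $u_1,\dots,u_m,\alpha(a_1),\dots,\alpha(a_n)$. It fixes a given element of $V_m$ if and only if their entries satisfy certain polynomial equations. By the Hilbert basis theorem, the equations coming from a sequence in $V_m^\N$ all follow from those coming from a finite initial segment. Hence $E_{G_m}^{V_m^\N}$ is smooth.

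On the standard Borel space of all tuples of the same form as a record, declare two tuples equivalent if their components in $V_m^\N$ lie in the same $G_m$-orbit and their other components are equal. This is a smooth CBER. The map taking $(x,t)$ to the record of $\sigma_t\mathbf T(x)$ is Borel, and it is countable-to-one by Lemma~\ref{record}. So the pullback $R'$ of this relation to $Y$ is a smooth CBER.

Suppose that $(\alpha,f)$ is an isomorphism of framed trees, and write $I_i'=u_if(I_i)$. Then
\[
u_if(I_i\cap gI_j)=I_i'\cap u_i\alpha(g)u_j^{-1}I_j'.
\]
So $(u_1,\dots,u_m;\alpha)$ takes the overlaps of the first tree bijectively to those of the second. It preserves shapes, and therefore preserves the order of the list. The edge lengths agree as well. Thus $R\subseteq R'$, and $R$ is smooth by (E1).
\end{proof}

Theorem~\ref{A} follows by dividing out the magnification.

\begin{thm}\label{main}
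For every $n\ge2$, the relation $E=E_{\Out(F)}^{\CV}$ is Borel hyperfinite.
\end{thm}
\begin{proof}
Write $x\mathrel{E'}y$ if $(x,s)\mathrel R(y,t)$ for some $s,t$. Then $E'\subseteq E$, and $E'$ is Borel hyperfinite by Proposition~\ref{smooth} and Lemma~\ref{flow}. By (E3), it remains to show that each $E$-class contains finitely many $E'$-classes.

Fix $x$, and write $\mathbf T(x)=(T(x);I_1(x),\dots,I_m(x))$. For each $y\mathrel Ex$, choose a homothety $f_y:T(x)\to T(y)$ which is equivariant with respect to some automorphism of $F$. Such a map preserves the property of being a special direction. So there is a permutation $\tau_y$ of $\{1,\dots,m\}$ such that $f_y$ takes the initial direction of $I_i(x)$ to a translate of the initial direction of $I_{\tau_y(i)}(y)$.

Suppose that $\tau_y=\tau_z$, and let $\lambda$ be the ratio of the homothety $f=f_zf_y^{-1}$. For each $i$, the arc $f(I_i(y))$ shares an initial segment with a translate of $I_i(z)$. So for $s$ large enough and $t=s-\log\lambda$, the map $f$ is an isomorphism from $\sigma_s\mathbf T(y)$ to $\sigma_t\mathbf T(z)$. Hence $y\mathrel{E'}z$, and the $E$-class of $x$ contains at most $m!$ classes of $E'$.
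\end{proof}

\begin{eg}
Let $\Sigma$ be an orientable hyperbolic surface of finite area with at least one cusp, so that $\pi_1(\Sigma)\cong F_n$. Passing to dual trees embeds the space of projective measured laminations of $\Sigma$ equivariantly in $\CV$. So the action of the mapping class group on the Thurston boundary is Borel hyperfinite. This is close to the results of \cite{PS21}, which were proved using unicorn paths.
\end{eg}

\section{Actions on Gromov boundaries}

Let $n\ge3$. The free factor graph, the cyclic splitting graph and the co-surface graph are countable hyperbolic graphs, and $\Out(F)$ acts on each with independent loxodromic elements (see \cite{BF14,Man14,DT17}). We recall the descriptions of their boundaries.

A tree in $\cv$ is \textbf{arational} if its action is not free and simplicial, but every non-trivial proper free factor acts freely and simplicially on its minimal subtree. Two trees are \textbf{compatible} if the sum of their length functions is a length function. A tree in $\cv$ is \textbf{$\mathcal Z$-averse} if no tree in $\cv$ is compatible both with it and with a splitting of $F$ over trivial or cyclic subgroups. It is \textbf{mixing} if every arc is covered by finitely many translates of any other arc.

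These are Borel properties. For arationality, a finitely generated subgroup acts freely and simplicially on its minimal subtree if and only if the translation lengths of its non-trivial elements are bounded away from $0$. Compatibility is a closed relation \cite[Appendix A]{GL17}, so the trees which are not $\mathcal Z$-averse form a $\sigma$-compact set. Mixing can be tested on arcs whose endpoints have rational codes.

For a mixing tree $T$, let $\Delta(T)\subseteq\CV$ be the set of trees obtained by replacing the metric of $T$ by a non-zero, non-atomic, invariant length measure. The cone of these measures is spanned by finitely many ergodic ones \cite[Section 5]{Gui00}, so $\Delta(T)$ is the convex hull of finitely many points of $\R^F$. We use the following results.
\begin{itemize}
\item[(B1)] There is a continuous equivariant surjection from the arational trees in $\CV$ to the boundary of the free factor graph. Arational trees are mixing, and the fiber containing $T$ is $\Delta(T)$ \cite{BR15,Ham12,Rey12}.
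\item[(B2)] There is a continuous equivariant surjection from the $\mathcal Z$-averse trees in $\CV$ to the boundary of the cyclic splitting graph. Each fiber contains a mixing tree $T$, and the mixing trees in that fiber form the set $\Delta(T)$ \cite{Hor16}.
\item[(B3)] The boundary of the co-surface graph embeds continuously and equivariantly in that of the free factor graph \cite{DT17}.
\end{itemize}

The following is Theorem~\ref{B}.

\begin{thm}\label{gromov}
For each of these three graphs $\mathcal G$, the relation $E_{\Out(F)}^{\partial\mathcal G}$ is Borel hyperfinite.
\end{thm}
\begin{proof}
By (B3) and (E3), it suffices to treat the first two graphs. By (B1) and (B2), there are an invariant Borel set $Z\subseteq\CV$ and a continuous equivariant surjection $q:Z\to\partial\mathcal G$ whose fibers are compact convex polytopes. Let $Z_0$ be the set of vertices of the fibers. The set $Z\setminus Z_0$ is the projection to the first coordinate of the Borel set
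\[
\{(x,y,z)\in Z^3:q(x)=q(y)=q(z),\ y\ne z,\ 2x=y+z\},
\]
whose sections are $\sigma$-compact. So $Z_0$ is Borel by the Arsenin--Kunugui theorem \cite[18.18]{Kec95}. It is invariant, because $\Out(F)$ acts linearly on length functions.

The restriction of $q$ to $Z_0$ is finite-to-one and onto, so it has a Borel section $s$. Write $\xi\mathrel{E'}\eta$ if $s(\xi)$ and $s(\eta)$ are in the same $\Out(F)$-orbit. This is a subrelation of $E_{\Out(F)}^{\partial\mathcal G}$, and it is Borel hyperfinite by Theorem~\ref{main}. If $\eta$ is in the orbit of $\xi$, then the orbit of $s(\eta)$ meets the finite set $q^{-1}(\xi)\cap Z_0$. So the orbit of $\xi$ contains finitely many $E'$-classes, and (E3) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{iso}]
Consider either $\Out(F)\car\partial\mathcal G$ or $F_2\car\partial F_2$. A probability measure invariant under a loxodromic element is concentrated on its two fixed points. Since there are independent loxodromic elements, the action has no invariant probability measure, and in particular no finite orbit. The limit set is a perfect Polish space on which every orbit is dense. So every invariant Borel function to $[0,1]$ is constant on a comeager subset of it, and the orbit equivalence relation is not smooth. Both relations are Borel hyperfinite, by Theorem~\ref{gromov} and \cite{DJK94}. By \cite[Theorem 9.1]{DJK94}, any two non-smooth hyperfinite CBERs without invariant probability measures are Borel isomorphic.
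\end{proof}

\section{Beyond very small trees}\label{beyond}

Some restriction on arc stabilizers is needed in Theorem~\ref{A}.

\begin{eg}
Each non-zero homomorphism $F\to\R$ makes the line into an $F$-tree. Up to scaling and reflection, these trees form a copy of $\R P^{n-1}$, on which $\Out(F)$ acts through $\mathrm{PGL}_n(\Z)$. The action of $\mathrm{PGL}_n(\Z)$ is essentially free for the Lebesgue measure class. For $n\ge3$ it is not amenable, because point stabilizers in $\mathrm{PGL}_n(\R)$ are not amenable (see \cite[Section 4.3]{Zim84}). So for $n\ge3$, the action of $\Out(F)$ on the projective length functions of all $F$-trees is not Borel hyperfinite.
\end{eg}

Our proof of Theorem~\ref{B} needs a finite set of very small trees canonically attached to each boundary point. We do not know how to find such sets for the free splitting graph, which leaves the following open.

\begin{qn}
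For $n\ge3$, is the action of $\Out(F_n)$ on the Gromov boundary of the free splitting graph Borel hyperfinite?
\end{qn}

\end{document}
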